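\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[shortlabels]{enumitem}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\kk}{\Bbbk}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\QQ}{\mathbb{Q}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\Db}{\mathbf{D}^{\mathrm{b}}}
\newcommand{\Dp}{\mathbf{D}^{\mathrm{perf}}}
\newcommand{\Dsg}{\mathbf{D}^{\mathrm{sg}}}
\newcommand{\Pinf}{\mathbb{P}^{\infty,2}}
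\newcommand{\RG}{\mathrm{R}\Gamma}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Cone}{Cone}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Coker}{Coker}
\DeclareMathOperator{\Ima}{Im}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\id}{id}

\title{Smooth and proper categorical models of nodal degenerations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $\cX/B$ be a smoothing of a singular complex projective variety $X$ with isolated singularities. We prove that $\Db(\cX)$ admits a functor to a smooth and proper family of categories over $B$, which is an equivalence away from the central fiber, if and only if $X$ is nodal of odd dimension and its singularity category is idempotent complete. The construction works for any number of nodes. It assumes neither a categorical absorption of singularities nor the existence of exceptional objects.
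\end{abstract}

\maketitle

\section{Introduction}

When a family of smooth projective varieties acquires a singular fiber, the family of their derived categories may still have a smooth and proper limit. In this paper we give a criterion for this in the case of isolated singularities.

We work over an algebraically closed field $\kk$. As in \cite{KS1}, by a \emph{smoothing} of a projective scheme $X$ of dimension $n\ge 1$ we mean a flat projective morphism $\cX\to B$ from a smooth variety to a smooth pointed curve $(B,o)$, which is smooth over $B\setminus\{o\}$ and has central fiber $X$.

\begin{definition}
A \emph{smooth and proper model} of a smoothing $\cX/B$ is a $B$-linear category $\cD$, smooth and proper over $B$, together with a $B$-linear functor
\[
\Pi\colon \Db(\cX)\longrightarrow \cD
\]
which is an equivalence over $B\setminus\{o\}$. In particular, $\cD_b\simeq\Db(\cX_b)$ for $b\ne o$.
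\end{definition}

Kuznetsov and Shinder proved that a model exists if the singularities of $X$ are absorbed by a semiorthogonal collection of \emph{$\Pinf$-objects}, that is, of objects whose $\Ext$-algebra is polynomial on one generator of degree $2$; see \cite[Theorems~1.5 and~1.8]{KS1}. For a nodal variety of odd dimension they obtain such objects from a suitable exceptional collection on the blowup of the nodes \cite[Theorem~6.1]{KS1}. A necessary condition for such an absorption is the idempotent completeness of the singularity category
\[
\Dsg(X):=\Db(X)/\Dp(X),
\]
and they show that this condition is sufficient for a threefold with a single node and $\mathrm{H}^{>0}(X,\cO_X)=0$; see \cite[Corollaries~6.9 and~6.18]{KS1}.

In general idempotent completeness does not imply absorption. For example, it holds for two curves of positive genus meeting at a node, while the derived category of their union is indecomposable \cite[Section~6]{KS2}. Our main result says that it is nevertheless exactly the condition for the existence of a model.

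\begin{theorem}\label{thm:main}
Let $X$ be a singular projective variety with isolated singularities.
\begin{enumerate}[label=\textup{(\roman*)}]
\item Assume that $\operatorname{char}\kk\ne2$, that $X$ is nodal of odd dimension, and that $\Dsg(X)$ is idempotent complete. Then every smoothing of $X$ has a smooth and proper model.
\item Conversely, assume that $\kk=\CC$ and that some smoothing of $X$ has a smooth and proper model. Then $X$ is nodal of odd dimension and $\Dsg(X)$ is idempotent complete.
\end{enumerate}
\end{theorem}

For a nodal threefold idempotent completeness is equivalent to \emph{maximal nonfactoriality}, which means that the class group surjects onto the sum of the class groups of the completed local rings at the nodes \cite[Corollary~3.8]{KPS}. This leads to the following explicit criterion.

\begin{corollary}\label{cor:threefolds}
A smoothing $\cX/B$ of a complex nodal threefold $X$ has a smooth and proper model if and only if $X$ is maximally nonfactorial. If $X$ is Fano, this holds if and only if the local monodromy on $\mathrm{H}^3(\cX_b,\QQ)$ is trivial.
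\end{corollary}

Our construction also applies to some nonisolated singularities. We say that $S_1,\dots,S_r\in\Db(X)$ form a \emph{full periodic exceptional collection} if they generate $\Dsg(X)$ up to direct summands and in this category
\[
\Hom(S_i,S_i[m])\cong\begin{cases}\kk,& m\text{ even},\\ 0,& m\text{ odd},\end{cases}
\qquad
\Hom(S_i,S_j[m])=0\quad\text{for $i>j$ and all $m$}.
\]

\begin{theorem}\label{thm:general}
Let $X$ be a projective scheme of positive dimension which has a smooth point and a full periodic exceptional collection. Then every smoothing of $X$ has a smooth and proper model.
\end{theorem}

Let us explain the idea of the proof. The $\Ext$-algebra of $S_i$ in $\Db(X)$ differs from a polynomial algebra by a finite-dimensional ideal. To remove this ideal, we adjoin to $\Db(\cX)$ new morphisms that link $S_i$ with the structure sheaves of finitely many smooth points of $X$, and we replace $S_i$ by an extension with these sheaves. The new morphisms live in the central fiber, so the other fibers do not change. The resulting objects push forward to an exceptional collection, and $\cD$ is its orthogonal.

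This last step is the one used in \cite{KS1}. The idea of creating an exceptional object by a suitable gluing appears in the work of Alexeev and Kuznetsov \cite{AK}. For a smoothing of a reducible curve with one node, they construct a smooth and proper family whose general fiber is $\Db(\cX_b)$ augmented by an exceptional object. In the even-dimensional nodal case, which Theorem~\ref{thm:main}(ii) excludes, a smooth and proper family exists after a ramified double cover of the base by \cite{K}.

Our models depend on choices, and in general they are not subcategories of $\Db(\cX)$. For nonisolated singularities we do not obtain a necessary and sufficient condition.

Sections~\ref{sec:cells} and~\ref{sec:points} are categorical, the key statement being Proposition~\ref{prop:key}. In Section~\ref{sec:models} we prove Theorems~\ref{thm:general} and~\ref{thm:main}(i). In Section~\ref{sec:obstructions} we prove Theorem~\ref{thm:main}(ii) and Corollary~\ref{cor:threefolds}.

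\subsubsection*{Notation}
A model over a neighbourhood of $o$ can be glued to the given family over $B\setminus\{o\}$. So we assume that $B=\Spec(R)$ and that $o$ is cut out by $t\in R$; thus $\kk=R/t$.

Our categories are dg-enhanced and, except for $\Dsg(X)$, idempotent complete. Functors are derived and $R$-linear. A category is \emph{proper} if all its complexes $\RHom(H,H')$ are perfect over $R$. An object is \emph{vertical} if a power of $t$ annihilates it. In a proper category the $\Ext$-spaces from and to a vertical object are finite-dimensional.

A functor between proper categories is \emph{perfect} if it lies in the thick subcategory generated by the functors $\RHom(H,-)\otimes_R H'$. A proper category is \emph{smooth} if its identity functor is perfect. If $T$ is perfect, then so is $\Phi\circ T\circ\Psi$ for any functor $\Phi$ and any functor $\Psi$ that has a left adjoint.

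For a finite-dimensional graded space $V$ we set $p(V):=\sum\dim(V^i)q^i$, and we write $\chi(V)$ for its value at $q=-1$. Laurent polynomials are compared coefficientwise. We abbreviate $\chi(\Ext^\bullet(H,H'))$ to $\chi(H,H')$.

\section{Central fibers and cell attachments}\label{sec:cells}

In this section we recall how the central fiber is recovered from an $R$-linear category, and we describe an operation that modifies a category over the point $o$ only.

\subsection{The central fiber}
Let $\cT$ be a proper category. We denote by $\cT_o$ the category of modules in $\cT$ over the $R$-algebra $\kk$; for instance, $\Db(\cX)_o=\Db(X)$. The forgetful functor $\iota_*\colon\cT_o\to\cT$ is conservative. Its left adjoint is $\iota^*=-\otimes_R\kk$, and its right adjoint is $\iota^*[-1]$.

The triangle of bimodules $\kk\otimes_R\kk\to\kk\to\kk[2]$ gives a functorial triangle
\[
\iota^*\iota_*P\longrightarrow P\xrightarrow{\ u\ }P[2],
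\]
cf.\ \cite[Section~4.2]{KS1}. Thus the $\Ext$-spaces in $\cT_o$ are graded $\kk[u]$-modules, composition is $\kk[u]$-bilinear, and there are long exact sequences
\begin{equation}\label{eq:les}
\cdots\to\Ext^{m-2}(P,P')\xrightarrow{\ u\ }\Ext^m(P,P')\xrightarrow{\ \iota_*\ }\Ext^m(\iota_*P,\iota_*P')\to\cdots.
\end{equation}
Any functor $\cT\to\cT'$ induces a functor $\cT_o\to\cT'_o$ that commutes with $\iota^*$, $\iota_*$, and $u$. We denote it by the same letter.

We call an object of $\cT_o$ \emph{perfect} if it lies in the thick subcategory generated by $\iota^*\cT$. For $\cT=\Db(\cX)$ this is the usual notion. By adjunction, the $\Ext$-spaces from and to a perfect object are finite-dimensional. We write $P\sim P'$ if $P$ and $P'$ are connected by a chain of morphisms with perfect cones.

\begin{definition}
An object $P\in\cT_o$ is an \emph{almost $\Pinf$-object} if $\Ext^\bullet(P,P)$ is a finitely generated $\kk[u]$-module of rank $1$. We denote its torsion submodule by $J(P)$.
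\end{definition}

This property is invariant under $\sim$. The quotient $\Ext^\bullet(P,P)/J(P)$ is a subalgebra of $\kk[u^{\pm1}]$ which is finite over $\kk[u]$, hence
\[
\Ext^\bullet(P,P)=\kk[u]\oplus J(P).
\]
By \eqref{eq:les} we have $\chi(\iota_*P,\iota_*P)=1$. If $J(P)=0$, then $P$ is a $\Pinf$-object and $\iota_*P$ is exceptional over $\kk$.

\subsection{Cell attachments}
The next lemma uses the standard construction of a deformed tensor category; cf.\ \cite{Ke}.

\begin{lemma}\label{lem:cells}
Let $\cT$ be a proper category, let $T$ be a perfect endofunctor of $\cT$ with vertical values and $T^2=0$, and let $v\colon T\to\id$ be a morphism. Then there are a proper category $\cT'$ and a functor $\Phi\colon\cT\to\cT'$ with a right adjoint $\Psi$ such that
\begin{enumerate}[label=\textup{(\roman*)}]
\item the unit $\id\to\Psi\Phi$ is isomorphic to the morphism $\id\to\Cone(v)$;
\item the cone of the counit $\Phi\Psi\to\id$ is perfect;
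\item $\Phi$ is an equivalence over $B\setminus\{o\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose a cofibrant dg-model of $\cT$ over $R$, a cofibrant bimodule $M$ representing $\RHom(-,T(-))$, and a chain map $M\to\cT$ representing $v$. Consider the tensor category
\[
\cT\oplus M[1]\oplus (M[1]\otimes_\cT M[1])\oplus\cdots,
\]
and add to its differential the derivation that extends $v$. Let $\cT'$ be the category of perfect modules over the result.

Since $T^2=0$, the tensor powers of $M$ of order at least $2$ are acyclic. So the subcomplex formed by the first two summands, which represents $\Cone(v)$, is quasi-isomorphic to the whole. This proves that $\cT'$ is proper, that restriction of modules defines a functor $\Psi\colon\cT'\to\cT$, and that (i) holds. The two-term resolution of the diagonal bimodule of a tensor category gives a triangle $\Phi T\Psi[1]\to\Phi\Psi\to\id$, which proves (ii). Finally, the image of $\Phi$ generates $\cT'$ and $T$ vanishes after inverting $t$, so (iii) follows from (i).
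\end{proof}

We call such a functor $\Phi$ a \emph{cell attachment}.

\section{Point extensions and $\Pinf$-objects}\label{sec:points}

In this section we show that an almost $\Pinf$-object can be turned into a $\Pinf$-object by gluing with categories of complexes supported at smooth points.

\subsection{Point extensions}
Let $n\ge1$, and set
\[
\kk[x]:=\kk[x_1,\dots,x_n],\qquad \cO:=R\otimes_\kk\kk[x],\qquad \fm:=(t,x_1,\dots,x_n).
\]
Let $\cZ\subset\Dp(\cO)$ be the subcategory of complexes supported at $\fm$, and let $\kappa\in\cZ_o$ be the residue field. The algebra $\Lambda:=\Ext^\bullet(\kappa,\kappa)=\Ext^\bullet_{\kk[x]}(\kk,\kk)$ has $p(\Lambda)=(1+q)^n$. Since $\kappa$ is the restriction of $\cO/(x)$, the morphism $\iota^*\iota_*\kappa\to\kappa$ splits. Hence $u$ vanishes on $\kappa$, and $\kappa$ is perfect.

Fix a proper category $\cS$ all of whose objects are vertical, and an object $F\in\cS$. For a functor $\Gamma\colon\cZ\to\cS$ we denote by $\cS_\Gamma$ the category of triples $(H,Z,\phi)$ with $H\in\cS$, $Z\in\cZ$, and $\phi\colon\Gamma Z\to H$. The complex of morphisms from $(H,Z,\phi)$ to $(H',Z',\phi')$ is the fiber of
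\begin{equation}\label{eq:triples}
\RHom(H,H')\oplus\RHom(Z,Z')\to\RHom(\Gamma Z,H'),\quad(\alpha,\lambda)\mapsto\alpha\phi-\phi'\Gamma(\lambda).
\end{equation}
The embeddings $H\mapsto(H,0,0)$ and $Z\mapsto(\Gamma Z,Z,\id)$ identify $\cS_\Gamma$ with the gluing of $\cS$ and $\cZ$ along the bimodule $\RHom(H,\Gamma Z)$; see \cite[Section~4]{KL}.

For $H\in\cS$ and $Y\in\Dp(\kk[x])$ we consider the functor
\[
H\boxtimes Y\colon\cZ\to\cS,\qquad Z\mapsto H\otimes_R(Y\otimes_{\kk[x]}Z).
\]
If $Y$ is supported at the origin, this functor is perfect. Indeed, if $t^m$ annihilates $H$, it is a direct summand of $\RHom(Y^\vee\otimes_\kk R/t^m,-)\otimes_RH$. We set
\[
\Gamma_0:=F\boxtimes\kk[x],\qquad\text{so that}\qquad\Gamma_0Z=F\otimes_RZ.
\]

\begin{definition}
A \emph{point extension} of $(\cS,F)$ is a pair $(\cS_\Gamma,F)$, where the functor $\Gamma$ is equipped with a morphism $\Gamma_0\to\Gamma$ whose cone is perfect.
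\end{definition}

The role of $F$ is to let us change the Euler characteristic of $J(P)$. The rest of the section is devoted to the proof of the following result.

\begin{proposition}\label{prop:key}
Let $P\in\cS_o$ be an almost $\Pinf$-object with $\chi(F,\iota_*P)=1$. After finitely many point extensions there is a morphism $P\to\tilde P$ such that $J(\tilde P)=0$ and its cone is perfect and right orthogonal to $\cS_o$.
\end{proposition}

We obtain $\tilde P$ by replacing $P$ several times with a triple $(P,Z,\phi)$, where $Z$ is a sum of shifts of $\kappa$. The cone of $P\to(P,Z,\phi)$ is $(0,Z,0)$, which is perfect and right orthogonal to $\cS_o$. The new object again satisfies the assumptions of the proposition. So we only need to keep track of $J(P)$.

We use the notation
\[
A:=\iota_*P,\qquad E:=\Ext^\bullet(P,P),\qquad J:=J(P),\qquad L:=\Ext^\bullet(A,A).
\]
By \eqref{eq:les} the kernel of $\iota_*\colon E\to L$ is $uE$. Set $h_P(\Gamma):=\Ext^\bullet(\Gamma\kappa,P)$. By adjunction,
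\begin{equation}\label{eq:h}
h_P(H\boxtimes Y)\cong\Ext^\bullet(H,A)\otimes\Ext^\bullet_{\kk[x]}(Y,\kk).
\end{equation}
For $\phi\in h_P(\Gamma)$ of degree $0$ and $P_\phi:=(P,\kappa,\phi)$, the analogue of \eqref{eq:triples} in the central fiber gives a long exact sequence of $\kk[u]$-modules
\begin{equation}\label{eq:delta}
\cdots\to\Ext^\bullet(P_\phi,P_\phi)\to E\oplus\Lambda\xrightarrow{\ \delta\ }h_P(\Gamma)\to\cdots,
\end{equation}
where $u$ acts by zero on $\Lambda$ and on $h_P(\Gamma)$. In the special case of $\Gamma=A\boxtimes\kk$ and $\phi=1\otimes1\in L\otimes\Lambda$ we have
\begin{equation}\label{eq:join}
\delta(\alpha,\lambda)=\iota_*\alpha\otimes1-1\otimes\lambda.
\end{equation}
Here we identify $\lambda$ with its transpose under the duality $\kk^\vee\cong\kk$.

\subsection{The first extension}
The first extension makes $J(P)$ larger, but it ensures that all the unwanted endomorphisms factor through a single morphism.

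Let $W$ be a finite-dimensional graded space, to be chosen later. Set
\[
\Omega:=A\boxtimes\kk,\qquad\Gamma':=\Gamma_0\oplus\Omega\oplus(W\otimes\Omega),\qquad\phi:=(0,1\otimes1,0).
\]
We write $\cS':=\cS_{\Gamma'}$ and $P':=P_\phi$, and we define $A'$, $E'$, $J'$, and $L'$ from $P'$ as above. Let $I\subset L'$ be the subspace of morphisms that factor through $A\to A'$.

\begin{lemma}\label{lem:first}
\begin{enumerate}[label=\textup{(\roman*)}]
\item There is an exact sequence $0\to K\to J'\to uJ\to0$ with $uK=0$. Moreover, $\chi(J')=\chi(J)-1$ and
\[
p(J')=p_0+q\,p(W^\vee)\,p(L)\,(1+q)^n,
\]
where $p_0$ does not depend on $W$.
\item We have $L'=\kk\oplus I$, and $\iota_*$ embeds $J'/uJ'$ into $I$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) By \eqref{eq:join} the kernel of $\delta$ consists of the pairs $(\alpha,\lambda)$ with $\lambda\in\kk$ and $\alpha-\lambda\in uE$. It projects isomorphically onto $\kk[u]\oplus uJ\subset E$. This gives the exact sequence, with $K=\Coker(\delta)[-1]$. The summand $h_P(W\otimes\Omega)=W^\vee\otimes L\otimes\Lambda$ splits off the cokernel, which gives the formula for $p(J')$.

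Since $\chi(\Lambda)=0$, the image of $\delta$ has Euler characteristic $\chi(J/uJ)$, and \eqref{eq:h} gives $\chi(h_P(\Gamma'))=\chi(F,A)=1$. Therefore
\[
\chi(J')=\chi(uJ)+\chi(J/uJ)-1=\chi(J)-1.
\]

(ii) The cone of $A\to A'$ is $(0,\kk,0)$, so $I$ is the kernel of the projection $L'\to\Ext^\bullet_\cO(\kk,\kk)$. We must check that the image of this projection is $\kk$.

Let $\psi\colon\Omega(\kk)\to A$ be the nonzero component of $\iota_*\phi$. The formula defining $\Omega$ makes sense on all of $\Dp(\cO)$, and the composition of $\psi$ with $A=\Omega(\cO)\to\Omega(\kk)$ is $\id_A$. Let $(\beta,\lambda)$ be the components of an element of $L'$ of positive degree, so that $\beta\psi=\psi\,\Omega(\lambda)$. Composing with $\Omega(\cO)\to\Omega(\kk)$ we get $\beta=0$, hence $\psi\,\Omega(\lambda)=0$.

Since $A=\iota_*P$, adjunction gives an isomorphism
\[
\Ext^\bullet(\Omega(V),A)\cong L\otimes\Ext^\bullet_\cO(V,\kk),
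\]
functorial in $V\in\Dp(\cO)$. By functoriality for $\cO\to\kk$, it takes $\psi$ to $1\otimes1$ modulo $L\otimes\Ext^{>0}_\cO(\kk,\kk)$. So $\psi\,\Omega(\lambda)=0$ implies $\lambda=0$, as required.

Finally, the description of $\Ker(\delta)$ shows that elements of $J'$ have zero component in $\Lambda$. Hence $\iota_*J'\subset I$, and the kernel of $\iota_*$ on $J'$ is $uJ'$.
\end{proof}

In the next lemma we use Thomason's theorem \cite[Theorem~2.1]{T}. It says that a strictly full triangulated subcategory which generates the ambient category up to direct summands is determined by its subgroup of the Grothendieck group: it contains every object whose class lies in that subgroup.

\begin{lemma}\label{lem:test}
The morphism $A\to A'$ factors through a morphism $c\colon C\to A'$ in $\cS'$ such that $\Ext^\bullet(C,A')=\kk\cdot c$.
\end{lemma}

\begin{proof}
Write $\Gamma'=\Omega\oplus\Xi$. The restriction functor $\cS'\to\cS_\Omega$ takes $A'$ to $A^\circ:=(A,\kk,\psi)$. Its left adjoint
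\[
(H,Z,\phi)\mapsto(H\oplus\Xi Z,Z,\phi\oplus\id)
\]
is the identity on $\cS$. So it is enough to prove the lemma for the morphism $A\to A^\circ$ in $\cS_\Omega$.

We make $\cS$ linear over $\cO$ through the homomorphism $\cO\to R$, $x_i\mapsto0$. Then $\Omega(V)=A\otimes_\cO V$. Let $\widehat\cS\supset\cS_\Omega$ be the category of triples $N=(H,V,A\otimes_\cO V\to H)$, where now $V=V(N)$ is any perfect complex over $\cO$. This category is $\cO$-linear.

The object $e:=(A,\cO,\id)$ satisfies $\RHom(e,N)=V(N)$. Thus $\Ext^\bullet(e,A^\circ)$ is spanned by one morphism, whose first component is $\id_A$. In particular, $A\to A^\circ$ factors through it. It remains to replace $e$ by an object of $\cS_\Omega$.

Let $U:=\Spec(\cO)\setminus\{\fm\}$. By \eqref{eq:triples}, for any $N,N'\in\widehat\cS$ the fiber of the map $\RHom(N,N')\to\RHom(V(N),V(N'))$ is supported at $\fm$. Therefore
\begin{equation}\label{eq:punctured}
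\begin{aligned}
\operatorname{colim}_m\RHom(N\otimes_\cO\fm^m,N')&\cong\RHom(N,N')\otimes_\cO\RG(U,\cO_U)\\
&\cong\RHom(V(N)|_U,V(N')|_U).
\end{aligned}
\end{equation}
The orthogonal ${}^\perp A^\circ\subset\widehat\cS$ is stable under $-\otimes_\cO\fm^m$. So \eqref{eq:punctured} shows that the complexes isomorphic to $V(N)|_U$ with $N\in{}^\perp A^\circ$ form a triangulated subcategory $\mathcal V\subset\Dp(U)$.

Composition with $e\to A^\circ$ identifies $\Ext^\bullet(A,e)=L$ with $\Ext^\bullet(A,A^\circ)=L$. Hence the cone of the coevaluation $A\to L^\vee\otimes e$ lies in ${}^\perp A^\circ$, and so $L^\vee\otimes\cO_U\in\mathcal V$. This object generates $\Dp(U)$ up to summands, because $U$ is quasi-affine. Its class is $\chi(L)[\cO_U]=[\cO_U]$. By Thomason's theorem, $\cO_U\in\mathcal V$.

Applying \eqref{eq:punctured} again, we find an object $N\in{}^\perp A^\circ$ and a morphism $N\to e$ such that $V(N)\to\cO$ is an isomorphism over $U$. Its cone $C$ belongs to $\cS_\Omega$, and the map $\Ext^\bullet(C,A^\circ)\to\Ext^\bullet(e,A^\circ)$ is an isomorphism. This proves the lemma.
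\end{proof}

\subsection{The second extension}
The second extension replaces $J'$ by a submodule.

Let $Y_0$ be the cone of a nonzero morphism $\kk[-n]\to\kk[x]$. The composition $\kk[-n]\to\kk[x]\to\kk$ is the top class of $\Lambda$, so it is nonzero. Consequently, every morphism from $Y_0$ to a shift of $\kk$ vanishes on $\kk[x]$.

For $Y\in\Dp(\kk[x])$ supported at the origin we set
\[
Q(Y):=\big(\Ext^\bullet(F,A)\otimes\Ext^\bullet(Y_0,\kk)\big)\oplus\Ext^\bullet(Y,\kk).
\]
This space does not depend on $W$, and $\chi(Q(Y))=1$.

\begin{lemma}\label{lem:second}
Let $\rho\colon J'\to Q(Y)$ be a surjective graded linear map that vanishes on $uJ'$. Then there are a point extension of $(\cS',F)$ and a triple $P''=(P',\kappa,\phi'')$ in its central fiber such that $J(P'')\cong\Ker(\rho)$ as $\kk[u]$-modules.
\end{lemma}

\begin{proof}
Write $h:=h_{P'}$ and $Q:=Q(Y)$. Using Lemma~\ref{lem:first}(ii), extend $\rho$ from $J'/uJ'$ to a graded map $\rho\colon I\to Q$. By Lemma~\ref{lem:test}, all elements of $I$ and of $\Ext^\bullet(F,A')=\Ext^\bullet(F,A)$ factor through $c$.

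Consider the functors
\[
\Gamma_1:=(F\boxtimes Y_0)\oplus(C\boxtimes Y),\qquad\Gamma_2:=I^\vee\otimes(C\boxtimes\kk).
\]
By \eqref{eq:h} we have $h(\Gamma_1)=Q$ and $h(\Gamma_2)=I\otimes\Lambda$. Factoring a basis of $I$ through $c$, we obtain a morphism $a\colon A'\boxtimes\kk\to\Gamma_2$ such that $h(a)$ is the inclusion $I\otimes\Lambda\subset L'\otimes\Lambda$.

Similarly, every homogeneous element of $Q$ is a sum of tensors $(c\circ f)\otimes g$. So it is the pullback of $c\otimes1\in h(C\boxtimes\kk)$ along a sum of morphisms $f\boxtimes g$. Applying this to the images under $\rho$ of a basis of $I$, we obtain a morphism $b\colon\Gamma_1\to\Gamma_2$ such that
\[
h(b)(\beta\otimes1)=\rho(\beta)\qquad\text{for }\beta\in I.
\]
By the property of $Y_0$ noted above, $b$ vanishes on $\Gamma_0\to F\boxtimes Y_0\to\Gamma_1$.

Define $\Gamma''$ by the triangle
\[
\Gamma''\longrightarrow(A'\boxtimes\kk)\oplus\Gamma_1\xrightarrow{\ (a,-b)\ }\Gamma_2.
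\]
The morphism $\Gamma_0\to\Gamma_1$ lifts to $\Gamma''$. The cone of the lift is an extension of shifts of $A'\boxtimes\kk$, $F\boxtimes\kk$, $C\boxtimes Y$, and $\Gamma_2$, so it is perfect. Thus $\Gamma''$ defines a point extension.

The map $h(\Gamma_2)\to(L'\otimes\Lambda)\oplus Q$ is injective. Since $L'=\kk\oplus I$, its image is complementary to $(1\otimes\Lambda)\oplus Q$. Hence $h(\Gamma'')\cong\Lambda\oplus Q$, and for $\beta\in I$ the class of $\beta\otimes1$ is $(0,\rho(\beta))$.

Let $\phi''\in h(\Gamma'')$ be the class of $1\otimes1$. By \eqref{eq:join} the map $\delta$ of \eqref{eq:delta} takes the form
\[
\kk[u]\oplus J'\oplus\Lambda\to\Lambda\oplus Q,\qquad(\gamma,\beta,\lambda)\mapsto(\gamma(0)-\lambda,\ \rho(\beta)).
\]
It is surjective, and its kernel is isomorphic to $\kk[u]\oplus\Ker(\rho)$.
\end{proof}

To apply this lemma we need enough complexes $Y$.

\begin{lemma}\label{lem:betti}
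Let $g\in\ZZ[q^{\pm1}]$ satisfy $g(-1)=0$. Then there is $w_0\in\ZZ[q^{\pm1}]$ such that for each $w\ge w_0$ we have
\[
g+w\,(1+q)^n=p(\Ext^\bullet(Y,\kk))
\]
for some $Y\in\Dp(\kk[x])$ supported at the origin.
\end{lemma}

\begin{proof}
The set of polynomials $p(\Ext^\bullet(Y,\kk))$ is closed under addition and under multiplication by $q^{\pm1}$, and it contains $(1+q)^n$. So it is enough to show that its image modulo $(1+q)^n$ contains $\pm(1+q)$.

Multiplication by the top class has rank $1$ on $\Lambda$. Therefore the cone of the top class $\kk[-n]\to\kk$ gives the polynomial
\[
(1+q^{1-n})(1+q)^n-(1+q),
\]
and the image contains $-(1+q)$. Furthermore,
\[
1+q\equiv-(1+q)\big((1+q)^{n-1}-1\big)\pmod{(1+q)^n},
\]
and the last factor has nonnegative coefficients.
\end{proof}

\begin{proof}[Proof of Proposition~\textup{\ref{prop:key}}]
Choose $m\ge1$ with $u^mJ=0$. We argue by induction on $m$.

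Assume that $m\ge2$. Choose a sum $Y$ of shifts of $\kk$ such that $p(Q(Y))\ge p(uJ)$. By Lemma~\ref{lem:first}(i) we have $p(uJ')\le q^2p(uJ)$ for all $W$. So we can choose $W$ such that $p(J'/uJ')\ge p(Q(Y))$.

Let $J^\dagger\subset J'$ be the kernel of $u^{m-1}$. It contains $K$, and it contains $uJ'$ because $u^mJ'=0$. Hence
\[
p(J'/J^\dagger)\le p(uJ)\le p(Q(Y))\le p(J'/uJ').
\]
It follows that there is a surjection $\rho\colon J'\to Q(Y)$ with $uJ'\subset\Ker(\rho)\subset J^\dagger$. Lemma~\ref{lem:second} then gives an object $P''$ with $u^{m-1}J(P'')=0$.

Assume that $m=1$. First take the point extension with $\Gamma=\Gamma_0$, and replace $P$ by $(P,V\otimes\kappa,0)$, where $V$ is a graded space. This adds to $J$ the summands
\[
V^\vee\otimes V\otimes\Lambda\qquad\text{and}\qquad V^\vee\otimes\Ext^\bullet(F,A)[-1].
\]
They are annihilated by $u$, and their total Euler characteristic is $-\chi(V)$. So we may assume that $uJ=0$ and $\chi(J)=2$.

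Then for any $W$ we have $uJ'=0$ and $\chi(J')=1$. Apply Lemma~\ref{lem:betti} to $g=p_0-p(Q(0))$. Since $p(L)\ge1$, we can choose $W$ such that $q\,p(W^\vee)\,p(L)\ge w_0$. By Lemma~\ref{lem:first}(i) there is then a complex $Y$ with $p(Q(Y))=p(J')$. Applying Lemma~\ref{lem:second} to an isomorphism $\rho\colon J'\to Q(Y)$, we get $J(P'')=0$.
\end{proof}

\section{Construction of smooth and proper models}\label{sec:models}

In this section we realize point extensions by cell attachments to $\Db(\cX)$, spending one smooth point of $X$ on each of them. We work under the assumptions of Theorem~\ref{thm:general}.

\subsection{Preparation}
For $P,P'\in\Db(X)$ the space $\Ext^\bullet(P,P')$ is bounded below and finite-dimensional in each degree. By \eqref{eq:les} it is therefore finitely generated over $\kk[u]$, and
\begin{equation}\label{eq:euler}
\chi(\iota_*P,\iota_*P')=\dim\Ext^{2m}(P,P')-\dim\Ext^{2m+1}(P,P')\qquad\text{for }m\gg0.
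\end{equation}
The cone of $u$ is perfect, and $u$ is nilpotent on perfect complexes. Hence $\Ext^\bullet(P,P')[u^{-1}]$ is the graded space of morphisms in $\Dsg(X)$. Thus the $S_i$ are almost $\Pinf$-objects, and $\Ext^\bullet(S_i,S_j)$ is finite-dimensional for $i>j$.

Let $\eta$ be the generic point of a component of $X$ that contains a smooth point. For each $i$ there is a morphism from a sum of shifts of sufficiently negative line bundles to $S_i$ which is an isomorphism at $\eta$. We replace $S_i$ by its cone. Then all the $S_i$ are supported on a closed subset $\Sigma\subset X$ whose complement contains infinitely many smooth points $z_1,z_2,\dots$ of $X$.

\begin{lemma}\label{lem:F}
There is an object $F_0\in\Db(X)$ supported on $\Sigma$ such that $\RG(F_0)=0$ and $\chi(\iota_*F_0,\iota_*S_j)=1$ for all $j$.
\end{lemma}

\begin{proof}
By \eqref{eq:euler} the matrix $\chi(\iota_*S_i,\iota_*S_j)$ is unitriangular. So some class in the Grothendieck group $\mathrm{G}_0(\Sigma)$ of coherent sheaves has the required Euler characteristics.

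This group is generated by the classes $[\cO_Z(m)]$, where $Z\subset\Sigma$ is integral and $m$ is so large that $\mathrm{H}^{>0}(\cO_Z(m))=0$. Choose $\dim\mathrm{H}^0(\cO_Z(m))$ points of $Z$ that impose independent conditions on the sections. The subsheaf of $\cO_Z(m)$ of sections vanishing at these points has no cohomology. Classes of points pair to zero with $\iota_*S_j$, because this object has rank $0$ on $\cX$. So we can take for $F_0$ a sum of shifts of such subsheaves.
\end{proof}

\subsection{Realization of point extensions}
We call a \emph{stage} the following data:
\begin{itemize}
\item a composition of cell attachments $\Db(\cX)\to\cT$;
\item a thick subcategory $\cS\subset\cT$ of vertical objects, and an object $F\in\cS$;
\item an infinite sequence of fully faithful functors $j_a\colon\cZ\to\cT$ whose images are pairwise orthogonal and lie in ${}^\perp\cS$;
\item morphisms of functors $\Gamma_0\to j_a$ whose cones take values in $\cS^\perp$.
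\end{itemize}

We first construct an initial stage. Let $F:=\iota_*F_0$ and $T:=F\otimes_R\RG(-)[-1]$. By Lemma~\ref{lem:F} we have $T^2=0$. Apply Lemma~\ref{lem:cells} with $v=0$. This freely adjoins a morphism $F\to\cO_\cX$, and in the resulting category $\cT$ we have
\begin{equation}\label{eq:initial}
\RHom_\cT(H,H')=\RHom_\cX(H,H')\oplus\big(\RG(H')\otimes_R\RHom_\cX(H,F)\big).
\end{equation}
Here and below we use the same letter for an object and its image.

Let $\cS\subset\cT$ be the thick subcategory generated by $F$ and the $\iota_*S_i$. \'Etale coordinates over $B$ at $z_a$ identify $\cZ$ with the category of complexes on $\cX$ supported at $z_a$, and this defines $j_a$. The morphism $\Gamma_0\to j_a$ is the composition
\[
F\otimes_R\RG(j_aZ)\to\cO_\cX\otimes_R\RG(j_aZ)\to j_aZ.
\]
All the conditions on a stage follow from \eqref{eq:initial}, because $z_a\notin\Sigma$ and $\RG(F)=0$.

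On $\Db(X)$ the functor $T$ takes values in perfect complexes, since $T(P)=\iota^*F\otimes_\kk\RG(P)[-1]$. So the functor $\Db(X)\to\cT_o$ changes the modules $\Ext^\bullet(P,P')$ only by finite-dimensional spaces. In particular, the properties of the $S_i$ noted above and the equalities $\chi(F,\iota_*S_j)=1$ remain true in $\cS$.

\begin{lemma}\label{lem:realize}
Given a stage and a point extension $(\cS_\Gamma,F)$ of $(\cS,F)$, there is a cell attachment $\Phi\colon\cT\to\cT'$ and a stage with category $\cT'$, subcategory $\cS_\Gamma$, and object $F$, such that $\Phi$ restricts to the embedding $\cS\subset\cS_\Gamma$.
\end{lemma}

\begin{proof}
Let $T_0\to\Gamma_0\to\Gamma$ be a triangle, so that $T_0\colon\cZ\to\cS$ is perfect. Induction of bimodules along $j_1$ extends $T_0$ to a perfect functor $T\colon\cT\to\cS$. Explicitly, it takes $\RHom(Z,-)\otimes_RH$ to $\RHom(j_1Z,-)\otimes_RH$.

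The functor $T$ vanishes on $(j_1\cZ)^\perp$, which contains $\cS$ and the $j_a\cZ$ with $a\ge2$. In particular $T^2=0$. By adjunction, the composition $T_0\to\Gamma_0\to j_1$ corresponds to a morphism $v\colon T\to\id$. Let $\Phi$ be the resulting cell attachment. Then
\[
\RHom(\Phi H,\Phi H')\cong\Cone\big(\RHom(H,TH')\to\RHom(H,H')\big).
\]
The first term vanishes if $H'\in(j_1\cZ)^\perp$ or if $H\in{}^\perp\cS$. So among the subcategories $\cS$ and $j_a\cZ$, only the morphisms from $\cS$ to $j_1\cZ$ change. For $H\in\cS$ we have $\RHom(H,j_1Z)\cong\RHom(H,\Gamma_0Z)$, so there is an isomorphism of bimodules
\[
\RHom(\Phi H,\Phi j_1Z)\cong\RHom(H,\Gamma Z).
\]
Thus $\Phi(\cS)$ and $\Phi(j_1\cZ)$ generate a copy of $\cS_\Gamma$.

The functors $\Phi j_a$ with $a\ge2$ complete it to a stage. Indeed, their images are left orthogonal to both components of $\cS_\Gamma$. The cone of $\Gamma_0Z\to j_aZ$ is still right orthogonal to $\cS$, and it is right orthogonal to $j_1\cZ$ because both $\Gamma_0Z$ and $j_aZ$ are.
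\end{proof}

\subsection{Proofs of the existence theorems}
We use the following criterion for smoothness.

\begin{lemma}\label{lem:smooth}
Let $\cD$ be a proper category, and let $\Pi\colon\Db(\cX)\to\cD$ be a functor with a right adjoint $\Pi^!$. Assume that the cone of $\Pi\Pi^!\to\id$ is perfect and that $\Pi$ takes all objects of $\Db(X)$ to perfect objects of $\cD_o$. Then $\cD$ is smooth.
\end{lemma}

\begin{proof}
It is enough to show that $\Pi$ is perfect, since then $\Pi\Pi^!$, and hence $\id_\cD$, is perfect.

Let $\cY:=\cX\times_B\cX$. For $\cK\in\Db(\cY)$ let $\Phi_\cK$ be the corresponding Fourier--Mukai endofunctor of $\Db(\cX)$. The objects $\cK$ such that $\Pi\Phi_\cK$ is perfect form a thick subcategory, and it contains $\Dp(\cY)$.

It also contains the pushforward of $G\boxtimes G'$ from $X\times X$ for any $G,G'\in\Db(X)$. Indeed, for this kernel
\[
\Pi\Phi_\cK(H)\cong\iota_*\big(\RG(X,G\otimes\iota^*H)\otimes_\kk\Pi(G')\big).
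\]
Since $\Pi(G')$ is perfect, this functor lies in the thick subcategory generated by the functors $\RG(\cX,\iota_*G\otimes-)\otimes_RH'$ with $H'\in\cD$. These are perfect, because $\iota_*G$ is a perfect complex on the smooth variety $\cX$.

Finally, $\cY$ is smooth away from $X\times X$. So $\Db(\cY)$ is thickly generated by $\Dp(\cY)$ and the image of $\Db(X\times X)$; see \cite[Proposition~2.7]{O}. The category $\Db(X\times X)$ is thickly generated by external products; see \cite[Section~6]{L}. Hence our subcategory contains $\cO_\Delta$.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:general}}]
Starting from the initial stage, we construct by descending induction a stage and objects $P_1,\dots,P_r\in\cS_o$ such that
\[
P_i\sim S_i,\qquad J(P_i)=0,\qquad\Ext^\bullet(P_i,P_j)=0\quad\text{for }i>j.
\]
Assume that $P_{j+1},\dots,P_r$ have been constructed, and let $P:=S_j$. The spaces $\Ext^\bullet(P_i,P)$ with $i>j$ are finite-dimensional.

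If they are not all zero, let $i$ be the largest index of a nonzero one, and let $f\in\Ext^d(P_i,P)$ be a nonzero element of maximal degree. Then $fu=0$, so $f$ factors through
\[
M:=\Cone\big(P_i[-2]\xrightarrow{\ u\ }P_i\big).
\]
The object $M$ is perfect, $\Ext^\bullet(P_i,M)=\kk$, and $\Ext^\bullet(P_{i'},M)=0$ for $i'>i$. So replacing $P$ by the cone of $M[-d]\to P$ decreases $\dim\Ext^\bullet(P_i,P)$ and preserves the vanishing for larger indices. Repeating this, we obtain $P\sim S_j$ with $\Ext^\bullet(P_i,P)=0$ for all $i>j$.

Since $F=\iota_*F_0$, the sequence \eqref{eq:les} shows that $\chi(F,\iota_*(-))$ vanishes on perfect objects. Hence $\chi(F,\iota_*P)=1$. We apply Proposition~\ref{prop:key} to $P$, realize the point extensions by Lemma~\ref{lem:realize}, and set $P_j:=\tilde P$. This completes the induction step.

Let $\Phi\colon\Db(\cX)\to\cT$ be the functor of the final stage. By \eqref{eq:les} the objects $\iota_*P_1,\dots,\iota_*P_r$ form an exceptional collection. As they are vertical, they generate an admissible subcategory, and we obtain an $R$-linear semiorthogonal decomposition
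\[
\cT=\langle\cD,\iota_*P_1,\dots,\iota_*P_r\rangle.
\]
Let $\Pi$ be the composition of $\Phi$ with the projection to $\cD$. The category $\cD$ is proper, and $\Pi$ is an equivalence over $B\setminus\{o\}$.

It remains to check the assumptions of Lemma~\ref{lem:smooth}. The property of having a right adjoint whose counit has a perfect cone is stable under composition. It holds for cell attachments, and it holds for the projection to $\cD$, whose counit is an isomorphism. Furthermore, the projection annihilates $P_i$, and $P_i\sim S_i$, so $\Pi(S_i)$ is perfect. Since $\Db(X)$ is thickly generated by $\Dp(X)$ and the $S_i$, the same is true for all objects of $\Db(X)$. Therefore $\cD$ is smooth.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}(i)}]
By \cite{O} the idempotent completion of $\Dsg(X)$ is the orthogonal sum of the singularity categories of the completed local rings at the nodes. Since $n$ is odd, Kn\"orrer periodicity \cite{Kn} identifies each summand with the category of finite-dimensional $\ZZ/2$-graded vector spaces. If $\Dsg(X)$ is idempotent complete, the generators of these summands come from $\Db(X)$. They form a full periodic exceptional collection, so Theorem~\ref{thm:general} applies.
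\end{proof}

\section{Obstructions}\label{sec:obstructions}

In this section we prove the converse. We assume that $\kk=\CC$ and that $\cX/B$ has a smooth and proper model $\Pi\colon\Db(\cX)\to\cD$. As before, $\cY=\cX\times_B\cX$.

\begin{lemma}\label{lem:kernel}
There is a perfect complex $\cK$ on $\cY$ which is isomorphic to $\cO_\Delta$ over $B\setminus\{o\}$.
\end{lemma}

\begin{proof}
For $H\in\cD$ the functor $\RHom(H,\Pi(-))$ has the form $\RG(\cX,G\otimes-)$ for a quasicoherent complex $G$, and its values are perfect over $R$. Pushing $G$ forward to a projective space over $B$ and using Beilinson's resolution, we see that $G\in\Db(\cX)=\Dp(\cX)$. So the functor is corepresented by $G^\vee$, which means that $\Pi$ has a left adjoint $\Pi^*$.

Since $\id_\cD$ is perfect, so is $\Pi^*\circ\id_\cD\circ\,\Pi$. This functor is the identity over $B\setminus\{o\}$, and we take its Fourier--Mukai kernel for $\cK$.
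\end{proof}

\subsection{Monodromy}

\begin{proposition}\label{prop:monodromy}
The specialization map $\mathrm{H}^\bullet(X,\QQ)\to\mathrm{H}^\bullet(\cX_b,\QQ)$ is surjective, so the local monodromy is trivial. If $X$ is singular with isolated singularities, then it is nodal and $n$ is odd.
\end{proposition}

\begin{proof}
Let $V\subset\mathrm{H}^\bullet(\cX_b,\QQ)$ be the image of the specialization map. Over a small disc around $o$, the cohomology of $\cX$ is that of $X$, and the cohomology of $\cY$ is that of $X\times X$. So the restriction of $\mathrm{ch}_n(\cK)$ to $\cX_b\times\cX_b$ lies in $V\otimes V$. This restriction is the class of the diagonal, which is a nondegenerate tensor. Hence $V=\mathrm{H}^\bullet(\cX_b,\QQ)$.

Assume that the singularities are isolated, and let $M_x$ be the Milnor fiber at a singular point $x$. In the monodromy-equivariant exact sequence
\begin{equation}\label{eq:vanishing}
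\mathrm{H}^n(X)\to\mathrm{H}^n(\cX_b)\to\bigoplus_x\mathrm{H}^n(M_x)\to\mathrm{H}^{n+1}(X)\to\mathrm{H}^{n+1}(\cX_b)\to0
\end{equation}
the first map is surjective, so the third is injective. Therefore the monodromy acts trivially on $\mathrm{H}^n(M_x)$, and its Lefschetz number on $M_x$ is $1+(-1)^n\mu_x$, where $\mu_x$ is the Milnor number.

By A'Campo's theorem \cite{AC}, the Lefschetz number of the monodromy at a critical point is zero. So $n$ is odd and $\mu_x=1$, that is, $x$ is a node.
\end{proof}

\subsection{Idempotent completeness}
Now let $X$ be nodal of odd dimension, with nodes $y_1,\dots,y_r$. Let $K_i$ be a matrix factorization of $t$ over $\widehat\cO_{\cX,y_i}$ corresponding to the generator of the local singularity category. We view it as a free $\ZZ/2$-graded module with an odd endomorphism whose square is $t$. Its dual $K_i^\vee$ is a factorization of $-t$, and $K_i\otimes K_i^\vee$ has homology $\CC$ in even degree.

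The partial derivatives of a potential act null-homotopically on its factorizations, and at a node they generate the maximal ideal. So the following analogues of Hochster's theta invariant \cite{H} are well defined. In all of them $G$ is a coherent sheaf, and $\chi$ is the Euler characteristic of a $\ZZ/2$-graded complex.
\begin{itemize}
\item The homomorphism $\ell_j\colon\mathrm{G}_0(X)\to\ZZ$ takes $G$ to $\chi(G\otimes K_j^\vee)$.
\item The homomorphism $\theta_{ij}\colon\mathrm{G}_0(\cY)\to\ZZ$ takes $G$ to $\chi(K_i\otimes G\otimes K_j^\vee)$. This is computed over the completion at $(y_i,y_j)$, with $K_i$ pulled back from the first factor and $K_j^\vee$ from the second.
\item The homomorphism $\vartheta_i\colon\mathrm{G}_0(X\times X)\to\mathrm{G}_0(X)$ takes $G$ to the difference of the even and odd homology of $K_i\otimes G$ on $\Spec(\widehat\cO_{X,y_i})\times X$. Both are coherent sheaves on $\{y_i\}\times X$.
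\end{itemize}
The Grothendieck group of the idempotent completion of $\Dsg(X)$ is $\ZZ^r$, and up to signs $\ell:=(\ell_1,\dots,\ell_r)$ is the natural map to it. By Thomason's theorem, $\Dsg(X)$ is idempotent complete if and only if $\ell$ is surjective.

\begin{lemma}\label{lem:fubini}
On the classes coming from $\mathrm{G}_0(X\times X)$ we have $\theta_{ij}=\ell_j\circ\vartheta_i$.
\end{lemma}

\begin{proof}
Let $(O,\mathfrak n)$ be the completed local ring of $X\times X$ at $(y_i,y_j)$. Let $d$ be the differential of the complex of $O$-modules $N:=K_i\otimes G$, and let $d'$ be that of $K_j^\vee$. For a $\ZZ/2$-graded $O$-module $M$ let $\mathsf h(M)$ be the homology of $(M\otimes K_j^\vee,d')$.

Over $O[s^{\pm1}]$ consider the complex $(N\otimes K_j^\vee,\,d+sd')$. Its homology is annihilated by $\mathfrak n$. It has the subcomplex $\Ker(d)\otimes K_j^\vee$, with quotient $\Ima(d)[1]\otimes K_j^\vee$. The connecting homomorphism has the form $a+sb$, where
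\[
a,b\colon\mathsf h(\Ima(d))\to\mathsf h(\Ker(d))
\]
do not depend on $s$, and $a$ is induced by the inclusion.

Let $\mathsf C$ be the cone of $a+sb$ over $O[s]$. The Euler characteristic of its fiber at $s=1$ is $\theta_{ij}(G)$. The homology of its fiber at $s=0$ is filtered as $\mathsf h(\Ker(d)/\Ima(d))$ is, by the cokernel and the kernel of $a$. So it has finite length, and its Euler characteristic is $\ell_j(\vartheta_i(G))$.

The homology of $\mathsf C$ is finitely generated over $O[s]$. It vanishes at every prime $\mathfrak p$ that does not contain $\mathfrak n$: for $s\notin\mathfrak p$ this was noted above, and for $s\in\mathfrak p$ it follows from the description of the fiber at $s=0$ and Nakayama's lemma. Hence $\mathsf C$ is perfect over $\CC[s]$, and its two fibers have the same Euler characteristic.
\end{proof}

\begin{proof}[Proof of Theorem~\textup{\ref{thm:main}(ii)}]
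By Proposition~\ref{prop:monodromy} it remains to show that $\ell$ is surjective. By Lemma~\ref{lem:kernel} and the localization sequence, the class $[\cO_\Delta]-[\cK]\in\mathrm{G}_0(\cY)$ comes from some $\gamma\in\mathrm{G}_0(X\times X)$.

A matrix factorization of a nonzerodivisor is exact modulo that element, so $\theta_{ij}(\cO_\cY)=0$. As $\cK$ is locally a finite complex of free modules, $\theta_{ij}(\cK)=0$. On the other hand, $\theta_{ii}(\cO_\Delta)=\chi(K_i\otimes K_i^\vee)=1$, while $\theta_{ij}(\cO_\Delta)=0$ for $i\ne j$ because $(y_i,y_j)\notin\Delta$. By Lemma~\ref{lem:fubini} the vectors $\ell(\vartheta_1\gamma),\dots,\ell(\vartheta_r\gamma)$ form the standard basis of $\ZZ^r$.
\end{proof}

\begin{proof}[Proof of Corollary~\textup{\ref{cor:threefolds}}]
The first statement follows from Theorem~\ref{thm:main} and \cite[Corollary~3.8]{KPS}. If a model exists, the monodromy is trivial by Proposition~\ref{prop:monodromy}.

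Conversely, let $X$ be Fano with $r$ nodes, and assume that the monodromy is trivial. Let $\delta_1,\dots,\delta_r\in\mathrm{H}_3(\cX_b,\QQ)$ be the vanishing cycles. The Picard--Lefschetz formula gives $\sum_i(\xi\cdot\delta_i)^2=0$ for all $\xi\in\mathrm{H}_3(\cX_b,\QQ)$, so all the $\delta_i$ are zero. Then the second map in \eqref{eq:vanishing} vanishes, and
\[
b_4(X)=b_4(\cX_b)+r=b_2(X)+r.
\]
By \cite[Section~3]{NS} the rank of $\operatorname{Cl}(X)/\operatorname{Pic}(X)$ equals $b_4(X)-b_2(X)=r$. So the image of $\operatorname{Cl}(X)$ in the sum of the local class groups has finite index. For a nodal Fano threefold this implies maximal nonfactoriality by \cite[Proposition~A.14]{KS3}.
\end{proof}

\begin{thebibliography}{KPS}

\bibitem[AC]{AC} N.~A'Campo, \emph{Le nombre de Lefschetz d'une monodromie}, Indag. Math. \textbf{35} (1973).

\bibitem[AK]{AK} V.~Alexeev and A.~Kuznetsov, \emph{Augmentations, reduced ideal point gluings and compact type degenerations of curves}, arXiv:2509.12429.

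\bibitem[H]{H} M.~Hochster, \emph{The dimension of an intersection in an ambient hypersurface}, in: Algebraic geometry (Chicago, 1980), Lecture Notes in Math. \textbf{862}, Springer, 1981.

\bibitem[KPS]{KPS} M.~Kalck, N.~Pavic, and E.~Shinder, \emph{Obstructions to semiorthogonal decompositions for singular threefolds I: K-theory}, arXiv:1910.09531.

\bibitem[Ke]{Ke} B.~Keller, \emph{Deformed Calabi--Yau completions}, J. Reine Angew. Math. \textbf{654} (2011).

\bibitem[Kn]{Kn} H.~Kn\"orrer, \emph{Cohen--Macaulay modules on hypersurface singularities I}, Invent. Math. \textbf{88} (1987).

\bibitem[K]{K} A.~Kuznetsov, \emph{Simultaneous categorical resolutions}, Math. Z. \textbf{300} (2022).

\bibitem[KL]{KL} A.~Kuznetsov and V.~Lunts, \emph{Categorical resolutions of irrational singularities}, Int. Math. Res. Not. (2015).

\bibitem[KS1]{KS1} A.~Kuznetsov and E.~Shinder, \emph{Categorical absorptions of singularities and degenerations}, \'Epijournal G\'eom. Alg\'ebrique, special volume in honour of C.~Voisin, Article~12; arXiv:2207.06477.

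\bibitem[KS2]{KS2} A.~Kuznetsov and E.~Shinder, \emph{Homologically finite-dimensional objects in triangulated categories}, arXiv:2211.09418.

\bibitem[KS3]{KS3} A.~Kuznetsov and E.~Shinder, \emph{Derived categories of Fano threefolds and degenerations}, arXiv:2305.17213.

\bibitem[L]{L} V.~Lunts, \emph{Categorical resolution of singularities}, J. Algebra \textbf{323} (2010).

\bibitem[NS]{NS} Y.~Namikawa and J.~Steenbrink, \emph{Global smoothing of Calabi--Yau threefolds}, Invent. Math. \textbf{122} (1995).

\bibitem[O]{O} D.~Orlov, \emph{Formal completions and idempotent completions of triangulated categories of singularities}, Adv. Math. \textbf{226} (2011).

\bibitem[T]{T} R.~Thomason, \emph{The classification of triangulated subcategories}, Compositio Math. \textbf{105} (1997).

\end{thebibliography}

\end{document}
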